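\documentclass{amsart}
\usepackage{amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}

\title{Curvature images, translating surfaces and ancient curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the strictly convex surfaces in $\R^3$ that translate under the flow by the power $\alpha$ of the Gauss curvature for $1/4<\alpha\le1/2$, and the strictly convex ancient solutions of the corresponding flow of plane curves for $1/3<\alpha<1$.
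\end{abstract}
\maketitle

\section{Introduction}
We work in $\R^n$ with $n=2$ or $n=3$. A \emph{strictly convex hypersurface} will mean the boundary of a closed convex set with interior points, provided this boundary is smooth and has positive Gauss curvature $\mathcal K$. Such a hypersurface is complete, but it need not be compact. Its outer unit normal is $\nu$.

For $\alpha>0$, consider strictly convex hypersurfaces moving by
\begin{equation}\label{flow}
\partial_tX=-\mathcal K^{\alpha}\nu .
\end{equation}
A solution is \emph{ancient} if it is defined for all sufficiently negative times. A \emph{translator} is a solution that moves with constant velocity, which we normalize to be $e_n$. A translator in $\R^3$ is the graph of a convex function $w$ on a convex domain $\Omega\subset\R^2$ such that
\begin{equation}\label{trans}
\det D^2w=(1+|Dw|^2)^{2-\frac1{2\alpha}},\qquad w(x)\to\infty\ \text{ as }x\to\partial\Omega .
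\end{equation}
The domain is not prescribed, and it may be the whole plane.

When $\alpha>1/2$, Urbas \cite{Ur} showed that translators, understood in a generalized sense, correspond to bounded convex domains of a fixed area. When $\alpha=1/4$, they are paraboloids by the theorem of J\"orgens \cite{Jo}. For $\alpha<1/4$ they were classified by B.~Choi, K.~Choi and Kim \cite{CCK}. In the remaining range $1/4<\alpha\le1/2$ there is a rotationally symmetric translator \cite{Ur}, and Jian and Wang \cite{JW} found infinitely many others for $\alpha<1/2$. To our knowledge, no classification was available for any power in this range. Our first theorem provides one for all of them.

\begin{theorem}\label{thm: trans}
Let $1/4<\alpha\le1/2$. For every positive definite symmetric $2\times2$ matrix $A$ with $\det A=1$, there is exactly one convex solution of \eqref{trans} with
\[w(0)=0,\qquad Dw(0)=0,\qquad D^2w(0)=A.\]
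Every translator in $\R^3$ is a translate of one of these graphs.
\end{theorem}

In the plane one can ask for all ancient solutions. For $\alpha=1$ they were determined by Daskalopoulos, Hamilton and \v{S}e\v{s}um \cite{DHS} and by Bourni, Langford and Tinaglia \cite{BLT}. For closed curves with $\alpha=1/3$ see Chen \cite{Ch1}, and with $\alpha<1/3$ see K.~Choi and Sun \cite{CS}. Ancient solutions in cylinders and slabs of higher dimension are studied in \cite{CCD,CCN}. Between $1/3$ and $1$, the best result we know is due to Bourni, Clutterbuck, Nguyen, Stancu, Wei and Wheeler \cite{BCN}, who use a dichotomy of Wang \cite{Wa} and Chen \cite{Ch2}.

\begin{thmA}
Let $n=2$ and $1/2<\alpha<1$. There is a closed convex ancient solution of \eqref{flow} contained in a strip, and every noncompact convex ancient solution moves by translation. If $\alpha>2/3$, this closed solution and the shrinking circle are the only closed convex ancient solutions, up to the symmetries of the flow.
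\end{thmA}

The uniqueness proof in \cite{BCN} needs the area under the translator to be finite, which fails for $\alpha\le2/3$. For $\alpha\le1/2$ the translator does not even lie in a strip. Our second theorem removes both restrictions.

\begin{theorem}\label{thm: curves}
Let $n=2$ and $1/3<\alpha<1$. Up to rigid motions, time translations and parabolic dilations, \eqref{flow} has exactly three strictly convex ancient solutions: the shrinking circle, the translator, and one closed solution that is not round.
\end{theorem}

Both proofs start from an idea of Ivaki \cite{Iv}. He pairs an evolving convex body with its curvature image, obtains an entropy whose derivative is the deficit in Minkowski's mixed volume inequality for the pair, and identifies limit shapes from the equality case, using Hausdorff convergence only. An ancient curve is a curvature image of the body whose support function is its speed, so his entropy applies directly (for contracting flows, compare Andrews \cite{An97}). We find a similar structure in the elliptic equation \eqref{trans}: the Minkowski integral of the sublevel sets of $w$ has a curvature function prescribed by $|Dw|$. This leads to an entropy for translators, which is monotone although \eqref{trans} has no scaling invariance.

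The entropies are defined in Section \ref{sec: entropy} and differentiated in Section \ref{sec: mono}. In Section \ref{sec: shape} they show that a solution which is not round collapses to a line at large scales. A related distinction between radial and degenerate behavior was found by Daskalopoulos and Savin \cite{DS} for homogeneous Monge--Amp\`ere equations. Section \ref{sec: exist} constructs solutions from ellipses, in the manner of \cite{Wa,JW}. In Section \ref{sec: proofs} we use the fact that two collapsing solutions cross only four times once one of them is slightly rotated. Classical zero counting then gives uniqueness, with no asymptotic expansion. For mean curvature flow, a parametrization of translators by their curvatures at the tip appears in \cite{HIMW}. Section \ref{sec: app} collects some consequences.

\section{Background and notation}
We write $u=(\cos\theta,\sin\theta)$. A prime denotes $\partial_\theta$, a dot denotes $\partial_s$, and $\av{g}$ is the mean of $g$ over the circle. The disk of radius $r$ about the origin is $B_r$. The positive constants $c,C$ may depend on $\alpha$ and on the solution, and $a\asymp b$ means $ca\le b\le Ca$.

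\subsection{Convex Geometry}
A reference for this subsection is \cite{Sch}. A convex body $K\subset\R^2$ has support function $h_K$, area $V(K)$, minimal width $W(K)$ and surface area measure $S_K=h_K''+h_K$. The density of $S_K$, when it exists, is the \emph{curvature function} $f_K$. We have
\begin{equation}\label{width}
V(K)\ge c\,W(K)\operatorname{diam}K .
\end{equation}
For a unit vector $e$ put $J_\pm=\{\theta:\pm u\cdot e\ge1/2\}$; these arcs have length greater than $2$. Projection onto $e^\perp$ shows that
\begin{equation}\label{tip}
S_K(J_\pm)\le2W\quad\text{if $K$ lies in a strip of width $W$ parallel to $e$.}
\end{equation}

\noindent\textbf{\emph{Mixed area:}} Set $V(g_1,g_2)=\frac12\int(g_1g_2-g_1'g_2')\,d\theta$ and $V(K,L)=V(h_K,h_L)=\frac12\int h_K\,dS_L$. Minkowski's inequality is
\[V(K,L)^2\ge V(K)V(L),\]
with equality only for homothetic bodies. We need a standard quantitative form. Let $\|g\|_*=\min_{y\in\R^2}\max_\theta|g-y\cdot u|$.

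\begin{lemma}\label{lem: stab}
If $V(L)=\pi$ and $V(h_L,g)=0$, then $\|g\|_*^2\le-C\av{h_L}^2V(g,g)$.
\end{lemma}
\begin{proof}
Expansion in a Fourier series gives $V(g,g)=\pi\av g^2-[g]^2$, where $[g]$ is a Hilbert seminorm equivalent to the $H^1$ norm of the part of $g$ of degree at least two. Here $[h_L]^2=\pi(\av{h_L}^2-1)$. The hypothesis and the Cauchy--Schwarz inequality give $\pi\av g^2\le(1-\av{h_L}^{-2})[g]^2$. Hence $\|g\|_*\le C[g]$ and $[g]^2\le-\av{h_L}^2V(g,g)$.
\end{proof}

\begin{definition}
Convex bodies $C_j$ with the origin in their interiors \emph{collapse} if there are unit vectors $e_j$ with
\[h_{C_j}(\pm e_j^\perp)\to0,\qquad h_{C_j}(\pm e_j)\to\infty .\]
They \emph{collapse to the line} $\R e$ if also $e_j\to e$. The same words are used for a continuous parameter.
\end{definition}
Given the first condition, the second holds as soon as the maxima of $h_{C_j}$ over both arcs $J_\pm$ belonging to $e_j$ tend to infinity.

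\begin{lemma}\label{lem: cross}
Suppose that $C_j$ and $\tilde C_j$ collapse to different lines. For large $j$, the set $\partial C_j\cap\tilde C_j$ has at most two components, and $h_{C_j}-h_{\tilde C_j}$ changes sign at most four times on the circle.
\end{lemma}
\begin{proof}
Over the interval $[-2,2]$ of the $e_j$-axis, $\partial C_j$ consists of two graphs. By convexity, their heights and Lipschitz constants tend to zero. In the same way, inside $B_2$ the body $\tilde C_j$ is given by
\[g_-(x\cdot\tilde e_j)\le x\cdot\tilde e_j^\perp\le g_+(x\cdot\tilde e_j),\]
where the Lipschitz constants of $g_\pm$ tend to zero. Since the limit lines differ, $C_j\cap\tilde C_j$ shrinks to the origin. For the same reason, both functions $x\cdot\tilde e_j^\perp-g_\pm(x\cdot\tilde e_j)$ are strictly monotone along each graph of $\partial C_j$ over $[-1,1]$. So each graph meets $\tilde C_j$ in a connected set.

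Suppose that $h_{C_j}-h_{\tilde C_j}$ has alternating signs at six cyclically ordered normals. At each of them choose a support point of the body with the larger support function. These points are cyclically ordered on the boundary of $\operatorname{conv}(C_j\cup\tilde C_j)$, and they lie alternately in $C_j\setminus\tilde C_j$ and $\tilde C_j\setminus C_j$. Thus the difference of the radial functions alternates in sign at six directions, and $\partial C_j\cap\tilde C_j$ has at least three components. This contradicts the first claim.
\end{proof}

\subsection{Differential Geometry}
We use the following known results.

\begin{fact}\label{fact: flow}
Let $n=2$ and $1/3<\alpha<1$.
\begin{enumerate}
\item Every convex body is the initial datum of a unique solution of \eqref{flow} that is smooth and strictly convex at later times. The solution shrinks to a point, and after rescaling it converges smoothly to a circle \cite{An98,An03}.
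\item If this solution starts at time $t_0$, then $(t-t_0)^{\alpha/(1+\alpha)}\mathcal K^\alpha$ is nondecreasing in $t$ at each fixed normal \cite{Chow,An94}.
\end{enumerate}
\end{fact}

\begin{fact}[Andrews \cite{An03}]\label{fact: ode}
If $1\le\gamma<3$ and $c>0$, then every positive $2\pi$-periodic solution of $g''+g=cg^{-\gamma}$ is constant.
\end{fact}

Comparison with dilates shows that the solution in Fact \ref{fact: flow} depends continuously on the initial body $K$. By H\"older's inequality it loses area at a rate at most $(2\pi)^\alpha P^{1-\alpha}$, where $P$ is the perimeter of $K$. So \eqref{width} gives
\begin{equation}\label{life}
\text{lifespan of }K\ \ge\ c\,W(K)(\operatorname{diam}K)^\alpha .
\end{equation}

\noindent\textbf{\emph{Legendre transform:}} Whenever translators in $\R^3$ are discussed, we assume $1/4<\alpha\le1/2$ and put
\[b=4-1/\alpha\in(0,2],\qquad \mu(r)=(1+r^2)^{-b/2}.\]
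We extend $w$ by $+\infty$ outside $\Omega$. The equation for its Legendre transform $v=w^*$ is
\begin{equation}\label{dual}
\det D^2v(y)=\mu(|y|).
\end{equation}
For Alexandrov solutions and their interior regularity we refer to \cite{Fi}.

\begin{lemma}\label{lem: super}
Let $w:\R^2\to\R\cup\{\infty\}$ be convex, lower semicontinuous and finite near some point. If $\det D^2w\ge1$ in the Alexandrov sense in the interior of its domain, then $w^*$ is finite everywhere.
\end{lemma}
\begin{proof}
Otherwise $w$ has finite asymptotic slope in some direction, say $e_1$. Subtract a linear function to make this slope zero, and translate so that $\{0\}\times[-2r,2r]$ lies in the interior of the domain. Then $w$ is nonincreasing in $x_1$, and $w(\tau,0)=o(\tau)$ as $\tau\to\infty$. For $\tau\ge0$ and $|x_2|\le2r$, convexity gives
\[2w(\tau,0)-C\le w(\tau,x_2)\le C .\]
So the oscillation of $w$ on $[0,3\tau]\times[-2r,2r]$ is $o(\tau)$. The subgradients on $[\tau,2\tau]\times[-r,r]$ therefore lie in a rectangle with sides $o(1)$ and $o(\tau)$. But they cover an area of at least $2r\tau$, a contradiction.
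\end{proof}

\begin{lemma}\label{lem: legendre}
The Legendre transform is a bijection between convex solutions of \eqref{trans} and smooth convex solutions of \eqref{dual} on $\R^2$. In particular, $Dw:\Omega\to\R^2$ is a diffeomorphism.
\end{lemma}
\begin{proof}
If $w$ solves \eqref{trans}, then $w^*$ is finite by Lemma \ref{lem: super}. Thus $Dw$ is onto, and $w^*$ solves \eqref{dual}.

Conversely, let $v$ solve \eqref{dual}. Put $w=v^*$ and $\Omega=Dv(\R^2)$, which is the interior of the domain of $w$. By lower semicontinuity it suffices to show that $w=\infty$ on $\partial\Omega$. Suppose $w(x_0)<\infty$ at a boundary point with outer normal $e_1$. Then $g(y)=v(y)-x_0\cdot y$ is bounded below and nonincreasing in $y_1$, so it is bounded on $[0,\infty)\times[-2,2]$. Hence $|\partial_2g|\le C$ on $[0,\infty)\times[-1,1]$, and $g(\tau,\cdot)$ converges uniformly on $[-1,1]$ as $\tau\to\infty$. On $\Pi=[\tau,\infty)\times[-1,1]$ we get
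\[|\partial_1g(y)|\le\frac2\tau\bigl(g(\tau/2,y_2)-g(\tau,y_2)\bigr)=o(1/\tau).\]
So $Dg(\Pi)$ has area $o(1/\tau)$. However, this area is $\int_\Pi\mu(|y|)\,dy\ge c/\tau$, because $b\le2$.
\end{proof}

\section{Curvature images and entropy functionals}\label{sec: entropy}
To each solution we attach convex bodies $K_s$ and $L_s$, $s>0$, whose support functions $h$ and $H$ satisfy $\dot H=h$. Given such a pair, define $R(s)$ and $\delta(s)$ by the first and third of the identities
\begin{equation}\label{pair}
V(L_s)=\pi R^2,\qquad V(K_s,L_s)=\pi R\dot R,\qquad V(K_s)=\pi(1-\delta)\dot R^2 .
\end{equation}
The second is the derivative of the first. By Minkowski's inequality $\delta\ge0$, with equality only when $K_s$ and $L_s$ are homothetic.

\subsection{Closed ancient curves}
Let the solution shrink to the origin at time zero, and let $L_s$ be the region it bounds at time $-s$. Then $h=\dot H=\mathcal K^\alpha$. Letting $t_0\to-\infty$ in Fact \ref{fact: flow}(2) gives $\dot h\le0$. Hence $h''+h=\partial_sf_{L_s}\ge0$, and $h$ is the support function of a convex body $K_s$ with the origin in its interior. Moreover,
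\begin{equation}\label{curvim1}
f_{L_s}=h^{-1/\alpha},\qquad sK_s\subset L_s .
\end{equation}

\begin{definition}
The entropy of a closed ancient curve is $\B=R^\alpha\dot R$.
\end{definition}
In the notation of \cite{Iv}, with $p=1-1/\alpha$, the body $L_s$ is homothetic to the curvature image $\Lambda_pK_s$, and $\B^{2/(1-\alpha)}$ is a constant multiple of $\B_p(K_s)$.

\subsection{Translating surfaces}
By Lemma \ref{lem: legendre} we may translate the graph so that $w(0)=0$ and $Dw(0)=0$. Let $K_s=\{w\le s\}$, and let $L_s$ have support function $H=\int_0^sh(\cdot,\sigma)\,d\sigma$. Since $\frac\sigma sK_s\subset K_\sigma\subset K_s$ for $\sigma\le s$, we have $\frac s2K_s\subset L_s\subset sK_s$. By \eqref{pair},
\begin{equation}\label{growth}
R\le s\dot R\le2R .
\end{equation}

Let $x(\theta,s)\in\partial K_s$ be the point with normal $u$, and write $Dw(x)=\rho u$. Then $\dot h=1/\rho$. As functions of $(s,\theta)$, the maps $x$ and $\rho u$ have Jacobians $f_{K_s}/\rho$ and $\rho\dot\rho$. So \eqref{trans} becomes $f_{K_s}=\mu(\rho)\rho^2\dot\rho$. Put
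\[M(r)=\int_0^r\tau\mu(\tau)\,d\tau,\qquad N(r)=\int_0^r\tau^2\mu(\tau)\,d\tau .\]
Integration in $s$ yields
\begin{equation}\label{curvim2}
f_{L_s}=N(\rho),\qquad V(K_s)=2\pi\av{M(\rho)} .
\end{equation}
The first identity takes the place of the curvature image relation in \eqref{curvim1}. Since $b\le2$, the function $M$ is unbounded.

\begin{definition}
Define $\bar\rho(s)$ by $2M(\bar\rho)=\dot R^2$. The entropy of a translator is $\B=N(\bar\rho)/R$.
\end{definition}
By \eqref{pair} and \eqref{curvim2}, $\av{M(\rho)}\le M(\bar\rho)$. As $Dw$ is onto, $\rho$ and hence $\bar\rho$ tend to infinity with $s$.

\section{Monotonicity of the entropies}\label{sec: mono}
\begin{lemma}\label{lem: mono1}
For a closed ancient curve, $\B\to1$ as $s\to0$, and
\[\frac{d\log\B}{d\log R}=-(1-\alpha)\delta .\]
\end{lemma}
\begin{proof}
By \eqref{pair} and \eqref{curvim1}, $R\dot R=\av{f_{L_s}^{1-\alpha}}$. Thus $\B=\av{(f_{L_s}/R)^{1-\alpha}}$, which tends to $1$ by Fact \ref{fact: flow}(1). Differentiating the first identity gives
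\[\dot R^2+R\ddot R=(1-\alpha)\av{h(h''+h)}=(1-\alpha)(1-\delta)\dot R^2 .\]
Finally, $d\log\B/d\log R=\alpha+R\ddot R/\dot R^2$.
\end{proof}

\begin{lemma}\label{lem: jensen}
For a translator,
\[\av{1/\rho}\ge1/\bar\rho,\qquad\av{N(\rho)/\rho}\le N(\bar\rho)/\bar\rho .\]
Equality in the second inequality implies that $\rho(\cdot,s)$ is constant.
\end{lemma}
\begin{proof}
Regard $1/r$ and $N(r)/r$ as functions of $M(r)$. The derivative of the first is $-1/(r^3\mu(r))$, so it is decreasing and convex. The derivative of the second is
\[1-\frac{N(r)}{r^3\mu(r)}=1-\int_0^1\tau^2\Bigl(\frac{1+r^2}{1+\tau^2r^2}\Bigr)^{b/2}d\tau .\]
This is strictly decreasing in $r$, and it exceeds $1-\int_0^1\tau^{2-b}d\tau\ge0$. So the second function is increasing and strictly concave. Now use Jensen's inequality and $\av{M(\rho)}\le M(\bar\rho)$.
\end{proof}

\begin{lemma}\label{lem: mono2}
For a translator, $\B\to1$ as $s\to0$, and
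\[\frac{d\log\B}{d\log R}\le-\frac{\bar\rho\dot R^2}{N(\bar\rho)}\,\delta .\]
If $\B$ is constant, then $w$ is radial.
\end{lemma}
\begin{proof}
Since $\det D^2w(0)=1$, the bodies $(2s)^{-1/2}K_s$ and $3(2s)^{-3/2}L_s$ converge as $s\to0$ to the same ellipse of area $\pi$. By \eqref{pair}, $R\sim(2s)^{3/2}/3$ and $\bar\rho\sim\dot R\sim(2s)^{1/2}$. Hence $\B\to1$.

Differentiating $V(h,H)=\pi R\dot R$ and using \eqref{pair} and \eqref{curvim2}, we obtain
\begin{equation}\label{second}
R\ddot R=\av{N(\rho)/\rho}-\delta\dot R^2 .
\end{equation}
Also $\partial_sN(\bar\rho)=\bar\rho\,\partial_sM(\bar\rho)=\bar\rho\dot R\ddot R$. Therefore
\[\frac{d\log\B}{d\log R}=\frac{\bar\rho}{N(\bar\rho)}\Bigl(\av{N(\rho)/\rho}-N(\bar\rho)/\bar\rho-\delta\dot R^2\Bigr),\]
and Lemma \ref{lem: jensen} applies. If $\B$ is constant, then $\rho$ is independent of $\theta$, and so is $h=\int_0^s\rho^{-1}d\sigma$.
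\end{proof}

In both problems we may now set $\beta=\lim_{s\to\infty}\B\in[0,1]$.

\section{Asymptotic shapes}\label{sec: shape}
\begin{proposition}\label{prop: curve}
If a closed ancient curve is not a shrinking circle, then $s^{\alpha/(1+\alpha)}K_s$ and $s^{-1/(1+\alpha)}L_s$ collapse as $s\to\infty$.
\end{proposition}
\begin{proof}
Write $W=W(L_s)$. Suppose that $W\ge cs^{1/(1+\alpha)}$ along a sequence $s_j\to\infty$. Since $R^{1+\alpha}/s\to(1+\alpha)\beta$, inequality \eqref{width} shows that $\beta>0$ and that $L_s/R$ is bounded for $s_j/2\le s\le s_j$, uniformly in $j$. By \eqref{curvim1}, so is $R^\alpha K_s$. Lemma \ref{lem: mono1} gives $\int^\infty\delta\,ds/s<\infty$. Thus we can choose times in these intervals along which
\[\delta\to0,\qquad L_s/R\to L,\qquad R^\alpha K_s\to K .\]
By \eqref{pair}, $V(L)=\pi$, $V(K,L)=\pi\beta$ and $V(K)=\pi\beta^2$. Hence $K$ is a translate of $\beta L$.

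The curvature function of $L_s/R$ is $(R^\alpha h)^{-1/\alpha}$, so $h_K^{-1/\alpha}$ is integrable by Fatou's lemma. As $h_K$ is Lipschitz and $1/\alpha>1$, it follows that $h_K>0$. We may therefore pass to the limit and get
\[f_L=h_K^{-1/\alpha},\qquad h_K''+h_K=\beta h_K^{-1/\alpha}.\]
By Fact \ref{fact: ode}, $h_K$ is constant. Then $L$ is a unit disk, $h_K=1$ and $\beta=1$. So $\B\equiv1$ and $\delta\equiv0$. This means that $h''+h$ is a multiple of $h^{-1/\alpha}$ for every $s$, and Fact \ref{fact: ode} shows that the solution is a shrinking circle.

We conclude that $W=o(s^{1/(1+\alpha)})$. Let $e$ be the direction of a strip of width $W$ containing $L_s$. Then $h(\pm e^\perp)\le W/s$. By \eqref{tip} and \eqref{curvim1}, $h\ge W^{-\alpha}$ somewhere on each of $J_\pm$. This proves the claim for $K_s$. The claim for $L_s$ follows from $sK_s\subset L_s$.
\end{proof}

For translators, the appropriate scale at large heights is
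\[\zeta(s)=\begin{cases}s^{(2-b)/(4-b)}&\text{if }b<2,\\ \sqrt{\log s}&\text{if }b=2.\end{cases}\]
Put $\gamma=3-b\in[1,3)$. For large $r$ we have $N(r)\sim r^\gamma/\gamma$, while $M(r)\asymp r^{2-b}$ if $b<2$ and $M(r)\asymp\log r$ if $b=2$. Consequently, for large $s$,
\begin{equation}\label{gauge}
N(1/\dot\zeta)\asymp s\zeta,\qquad M(1/\dot\zeta)\asymp\zeta^2,\qquad s\dot\zeta\le\zeta .
\end{equation}

\begin{lemma}\label{lem: orders}
For large $s$ we have $\dot R\le C\zeta$. If $\beta=0$, then $\av h/\zeta\to\infty$. If $\beta>0$, then $\bar\rho\asymp1/\dot\zeta$, $\dot R\asymp\zeta$ and $R\asymp s\zeta$.
\end{lemma}
\begin{proof}
For large $r$, the function $\Theta=N/\sqrt M$ is comparable to $r^{2-b/2}$ if $b<2$, and to $r/\sqrt{\log r}$ if $b=2$. By \eqref{growth} and \eqref{gauge},
\[\Theta(\bar\rho)\asymp\B s\asymp\B\,\Theta(1/\dot\zeta).\]
So $\bar\rho\dot\zeta$ is bounded above, tends to zero if $\beta=0$, and is bounded away from zero if $\beta>0$. The claims follow from $\dot R^2=2M(\bar\rho)$, from \eqref{growth}, and from $\partial_s\av{h}\ge1/\bar\rho$, which is Lemma \ref{lem: jensen}.
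\end{proof}

\begin{proposition}\label{prop: surface}
If $w$ is not radial, then $K_s/\zeta(s)$ collapses as $s\to\infty$.
\end{proposition}
\begin{proof}
Suppose that $W(K_{s_j})\ge c\zeta(s_j)$ for some $s_j\to\infty$. Steps 1 and 2 show that $w$ is then radial. We pass to subsequences without comment.

\emph{Step 1: A limit shape.} By \eqref{width} and Lemma \ref{lem: orders}, $\operatorname{diam}K_{s_j}\le C\zeta(s_j)$, and hence $\beta>0$. On the intervals
\[I_j=\{s:\tfrac14\zeta(s_j)\le\zeta(s)\le\zeta(s_j)\}\]
the support functions $\hat h=h/\dot R$ and $\hat H=H/R$ are uniformly bounded. By \eqref{pair}, $V(\hat H,\hat h-\hat H)=0$ and $V(\hat h-\hat H,\hat h-\hat H)=-\pi\delta$. Thus Lemma \ref{lem: stab} and \eqref{growth} give
\begin{equation}\label{slow}
\|\hat h-\hat H\|_*\le C\sqrt\delta,\qquad\|\partial_s\hat H\|_*=\frac{\dot R}R\|\hat h-\hat H\|_*\le\frac{C\sqrt\delta}s\qquad\text{on }I_j .
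\end{equation}
Lemmas \ref{lem: mono2} and \ref{lem: orders} imply $\int^\infty\delta\zeta/(s^2\dot\zeta)\,ds<\infty$. Since $\int_{I_j}\dot\zeta/\zeta\,ds=\log4$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{small}
\int_{I_j}\sqrt\delta\,\frac{ds}s\to0 .
\end{equation}
So there is a convex body $L$ of area $\pi$ with $\|\hat H-h_L\|_*\to0$ uniformly on $I_j$. In particular, the measures $R^{-1}N(\rho)\,d\theta$ converge weakly to $S_L$, uniformly for $s\in I_j$.

Because $ds/s\ge d\log\zeta$, we can use \eqref{small} to choose $s_j^\pm\in I_j$ such that
\[\zeta(s_j^-)\le\tfrac12\zeta(s_j),\qquad\zeta(s_j^+)\ge\tfrac34\zeta(s_j),\qquad\delta(s_j^\pm)\to0 .\]
Define
\[\Delta_j=\int_{s_j^-}^{s_j^+}\frac{ds}{\bar\rho}\asymp\zeta(s_j),\qquad
F_j=\frac1{\Delta_j}\int_{s_j^-}^{s_j^+}\frac{ds}\rho=\frac{h(\cdot,s_j^+)-h(\cdot,s_j^-)}{\Delta_j}.\]
The functions $F_j$ are positive, uniformly bounded and uniformly Lipschitz, and $\av{F_j}\ge1$ by Lemma \ref{lem: jensen}. By \eqref{slow} they converge uniformly to a function of the form
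\begin{equation}\label{limitF}
F=\lambda h_L+y\cdot u,\qquad\lambda=\lim_{j\to\infty}\frac{\dot R(s_j^+)-\dot R(s_j^-)}{\Delta_j}.
\end{equation}
We have $F\ge0$ and $\av F\ge1$, so $\lambda>0$. Also $\int F\,dS_L=2\pi\lambda$.

\emph{Step 2: The limit is a curvature image of itself.} We use Minty's monotonicity argument. For a positive continuous function $\chi$ on the circle,
\[\Bigl(\frac1\rho-\frac\chi{\bar\rho}\Bigr)\frac{N(\rho)-N(\bar\rho/\chi)}R\le0 .\]
Integrate this over the circle and over $[s_j^-,s_j^+]$, and divide by $\Delta_j$. By \eqref{second},
\[\frac1{\Delta_j}\iint\frac{N(\rho)}{\rho R}\,d\theta\,ds\ge\frac{2\pi}{\Delta_j}\int_{s_j^-}^{s_j^+}\ddot R\,ds\longrightarrow2\pi\lambda=\int F\,dS_L .\]
The other three terms converge by Step 1, since $N(\bar\rho/\chi)/R\to\beta\chi^{-\gamma}$ uniformly. We obtain
\[\int(F-\chi)\,(dS_L-\beta\chi^{-\gamma}d\theta)\le0 .\]
Taking $\chi=F+\varepsilon$ and letting $\varepsilon\downarrow0$ shows that $F^{-\gamma}$ is integrable. As $F$ is Lipschitz and $\gamma\ge1$, we get $F>0$. Next take $\chi=F\pm\varepsilon\psi$ with $\psi$ continuous, divide by $\varepsilon$, and let $\varepsilon\downarrow0$. This gives $f_L=\beta F^{-\gamma}$.

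By \eqref{limitF}, $F''+F=\lambda\beta F^{-\gamma}$, so $F$ is constant by Fact \ref{fact: ode}. Then $L$ is a unit disk, and $\beta=F^\gamma\ge1$. Hence $\B\equiv1$, and $w$ is radial by Lemma \ref{lem: mono2}.

\emph{Step 3: The two ends.} Since $w$ is not radial, we now know that $W=W(K_s)=o(\zeta(s))$. Let $e$ be the direction of a strip of width $W$ containing $K_s$. For $\sigma\le s$ we have $L_\sigma\subset\sigma K_s$. By \eqref{tip} and \eqref{curvim2}, $N(\rho(\cdot,\sigma))\le2\sigma W$ on a subset of each of $J_\pm$ of length at least $1$. Therefore
\[\int_{J_\pm}\dot h(\theta,\sigma)\,d\theta\ge\frac1{N^{-1}(2\sigma W)} .\]
Restrict to those $\sigma\le s$ with $\zeta(\sigma)\ge\zeta(s)/2$. By \eqref{gauge}, $2\sigma W=o\bigl(N(1/\dot\zeta(\sigma))\bigr)$ uniformly in this range. Since $N(\varepsilon r)\ge\varepsilon^3N(r)$ for $\varepsilon\le1$, the right side above divided by $\dot\zeta(\sigma)$ tends to infinity uniformly. Integrating in $\sigma$ gives $\zeta(s)^{-1}\int_{J_\pm}h(\theta,s)\,d\theta\to\infty$, as required.
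\end{proof}

\section{Existence}\label{sec: exist}
\begin{proposition}\label{prop: exist1}
For each $a\in(0,1]$, equation \eqref{dual} has a smooth convex solution on $\R^2$ such that $v(0)=0$, $Dv(0)=0$, and $D^2v(0)$ has eigenvalues $a$ and $1/a$.
\end{proposition}
\begin{proof}
Fix $r\ge2$. Let $E$ be an open ellipse of area $2\pi M(r)$, symmetric in both coordinate axes. By the theorems of Brenier \cite{Br} and Caffarelli \cite{Ca}, there is a unique convex function $w$ on $E$ with $w(0)=0$ whose gradient pushes Lebesgue measure to $\mu(|y|)\,dy$ on $B_r$, and this gradient is a diffeomorphism. By uniqueness, $w$ is even in each variable. Extend $w$ continuously to $\bar E$ and by $\infty$ elsewhere. Then $v=w^*$ solves \eqref{dual} in $B_r$, and $0\le v\le h_E$.

Let $a(E)$ be the smaller eigenvalue of $D^2v(0)$, and put $\tau=\min\{v(e_1),v(e_2)\}$. We claim that $a(E)\asymp\tau$, with constants independent of $r$ and $E$. Say $\tau=v(e_1)$. The set $\{v<\tau\}$ meets the axes in intervals of half-lengths $1$ and $d\le1$. It lies between the corresponding rhombus and rectangle, and so is compactly contained in $B_2$. The function $v(y_1,dy_2)/d$ solves a Monge--Amp\`ere equation whose right side has uniform smooth bounds and a uniform positive lower bound, and its section of height $\tau/d$ lies between $B_{1/2}$ and $B_2$. Comparison with quadratics gives $\tau/d\asymp1$. By Pogorelov's interior estimate, its Hessian at the origin is comparable to the identity. Thus $a(E)\asymp d\asymp\tau$.

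By uniqueness and the interior estimates, $a(E)$ is continuous in $E$. It equals $1$ for a disk. It tends to zero when $E$ degenerates, because $v\le h_E$. So for each $r$ there is a pair $v_r,w_r$ as above with $a(E)=a$.

For these pairs $d\asymp\tau\asymp a$. Hence the $v_r$ have uniform smooth bounds near the origin. Moreover $v_r(y)\ge\tau|y|/2$ for $|y|\ge2$, so the $w_r$ are uniformly bounded near the origin. Along a sequence $r\to\infty$, the epigraphs of $v_r$ and $w_r$ converge to those of conjugate convex functions $v$ and $w$, and the functions converge locally uniformly in the interiors of the limit domains \cite[Theorems 7.6, 7.17, 11.34]{RW}. The inequality $\det D^2w_r\ge1$ passes to the limit, so $v$ is finite by Lemma \ref{lem: super}. Thus $v$ is an Alexandrov solution of \eqref{dual} on $\R^2$. In two dimensions such a solution is strictly convex and smooth \cite{Fi}. The bounds near the origin show that $D^2v(0)$ has the required eigenvalues.
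\end{proof}

For a planar convex body $L$ put
\[\eta(L)=\Bigl|\int e^{2i\theta}dS_L\Bigr|\Big/\int dS_L\in[0,1).\]
This quantity is continuous and invariant under similarities. It vanishes for disks, and it tends to $1$ when $W(L)/\operatorname{diam}L\to0$.

\begin{proposition}\label{prop: exist2}
For $1/3<\alpha<1$ there is a closed strictly convex ancient solution in the plane that is not round.
\end{proposition}
\begin{proof}
Flow a sequence of ellipses $E_j$ whose axis ratios tend to infinity. By Fact \ref{fact: flow}, for large $j$ the flow passes through a body $C_j$ with $\eta(C_j)=1/2$. Rescale and translate so that $V(C_j)=\pi$ and the flow shrinks to the origin at time zero. The $C_j$ have bounded ratio of diameter to width, so a subsequence converges to a convex body $C_\infty$. By comparison with circles, they occur at times in a compact subset of $(-\infty,0)$.

Every earlier slice contains $C_j$. By \eqref{life}, such a slice at time $t$ has diameter at most $C|t|^{1/\alpha}$. The rescaled ellipses have diameters tending to infinity, so the initial times tend to $-\infty$. Choose a subsequence along which the slices at all large negative integer times converge. By continuous dependence and Fact \ref{fact: flow}(1), the flows of the limit bodies form a smooth, strictly convex ancient solution. It passes through $C_\infty$, and $\eta(C_\infty)=1/2$.
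\end{proof}

\section{Proofs of Theorems \ref{thm: trans} and \ref{thm: curves}}\label{sec: proofs}
\subsection{Proof of Theorem \ref{thm: trans}}
Existence follows from Proposition \ref{prop: exist1}, Lemma \ref{lem: legendre} and a rotation. By the same lemma, every translator has a lowest point, and $\det D^2w=1$ there. It remains to prove uniqueness.

Let $w$ and $\tilde w$ be nonradial solutions with the same $2$-jet at the origin, as in the theorem, and suppose that they differ. Both are real analytic, by ellipticity. If they agreed near the origin, analytic continuation and the boundary condition in \eqref{trans} would make them equal. Their difference $\phi_0$ solves a linear elliptic equation with no zeroth order term. So its leading Taylor polynomial has degree at least three and is harmonic after a linear change of variables.

We can therefore find six segments from the origin to a small circle $\partial B_r$, in cyclic order, on which $\phi_0$ is alternately positive and negative away from the origin. Let $T_+$ be the union of the three positive segments and $T_-$ the union of the others. Choose $\varepsilon>0$ with $|\phi_0|>2\varepsilon$ at the six outer endpoints.

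By Proposition \ref{prop: surface}, there are $s_j\to\infty$ such that $K_{s_j}/\zeta(s_j)$ and $\tilde K_{s_j}/\zeta(s_j)$ collapse to lines. Rotate $\tilde w$ by a small angle, chosen so that these lines differ and the new difference $\phi=w-\tilde w$ satisfies $|\phi-\phi_0|<\varepsilon$ on $\bar B_r$. Then $\phi(0)=0$, and
\[\pm\phi>-\varepsilon\ \text{ on }T_\pm,\qquad\pm\phi>\varepsilon\ \text{ at the outer endpoints of }T_\pm .\]
Fix a large $s=s_j$ and let $D=K_s\cap\tilde K_s$, whose interior contains $\bar B_r$. By Lemma \ref{lem: cross}, the set
\[\partial D\cap\{\phi\ge0\}=\partial K_s\cap\tilde K_s\]
has at most two components.

The function $\phi$ satisfies the maximum principle in $D$. So each outer endpoint of $T_+$ can be joined to $\partial D$ by a path in $D\cap\{\phi>\varepsilon\}$, and each outer endpoint of $T_-$ by a path in $D\cap\{\phi<-\varepsilon\}$. Two of the three positive paths end in the same component of $\partial D\cap\{\phi\ge0\}$. Together with an arc of that component and two segments of $T_+$, they form a loop $\Gamma$ in $D\cap\{\phi>-\varepsilon\}$.

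This loop meets $T_-$ only at the origin. Near the origin it consists of two segments, with a segment of $T_-$ on either side. Hence $\Gamma$ has nonzero winding number about some outer endpoint of $T_-$. But that endpoint is joined to $\partial D$ inside $\{\phi<-\varepsilon\}$, and from there to infinity outside $D$, without meeting $\Gamma$. This contradiction shows that nonradial solutions are determined by $A$.

A nonradial solution with $A=\operatorname{Id}$ would therefore coincide with all its rotations, which is impossible. Finally, a radial solution has $A=\operatorname{Id}$, and it is determined by the identity $2M(|Dw|)=|x|^2$ from \eqref{curvim2}. \qed

\subsection{Proof of Theorem \ref{thm: curves} for closed curves}
Call a closed strictly convex ancient solution an \emph{oval} if it is not a shrinking circle. Ovals exist by Proposition \ref{prop: exist2}.

\begin{lemma}\label{lem: moments}
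Let $f$ and $\tilde f$ be the curvature functions of two ovals at a common time. If $f-\tilde f$ is orthogonal to $1$, $\cos2\theta$ and $\sin2\theta$, then $f=\tilde f$.
\end{lemma}
\begin{proof}
Curvature functions are orthogonal to $\cos\theta$ and $\sin\theta$. So if $f\ne\tilde f$, the Sturm--Hurwitz theorem shows that $f-\tilde f$ changes sign at least six times. The same holds for the difference $h-\tilde h$ of the speeds, and it still holds after a sufficiently small rotation of the second oval. Both speeds satisfy
\begin{equation}\label{speed}
\partial_th=\alpha h^{1+1/\alpha}(h''+h).
\end{equation}
Their difference solves a linear parabolic equation on the circle, so its number of sign changes is nonincreasing in $t$ \cite{Ang}. Thus there are at least six sign changes at all earlier times.

By Proposition \ref{prop: curve}, along some sequence $t\to-\infty$ the bodies with support functions $|t|^{\alpha/(1+\alpha)}h$ and $|t|^{\alpha/(1+\alpha)}\tilde h$ collapse to lines. We may choose the rotation so that these lines differ. This contradicts Lemma \ref{lem: cross}.
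\end{proof}

Along an oval, $\eta\to1$ as $t\to-\infty$ by Proposition \ref{prop: curve}, and $\eta\to0$ at extinction. Call an oval \emph{normalized} if it shrinks to the origin at time $0$, the last time at which $\eta=1/2$ is $-1$, and $\int e^{2i\theta}f\,d\theta$ is real and positive at that time. Every oval can be normalized by translations in space and time, a parabolic dilation and a rotation. These are determined up to the rotation by $\pi$. By Lemma \ref{lem: moments}, that rotation takes each slice to a translate of itself, and the translation vanishes because the extinction point is the origin. So every oval has exactly one normalized copy.

Now take two normalized ovals, and a time $t<-1$ at which the first has $\eta>0$. Some slice of the second has the same value of $\eta$. After a dilation, a rotation and a time translation of the second oval, Lemma \ref{lem: moments} applies at time $t$. Hence a copy of the second oval agrees with the first at time $t$, and so on $[t,0)$. This copy is then normalized, and so it is the second oval itself. Letting $t\to-\infty$ proves that the two ovals coincide. \qed

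\subsection{Proof of Theorem \ref{thm: curves} for noncompact curves}
Let $G_t$ be the closed convex regions bounded by the solution. We first extend the Harnack inequality to them. Fix times $t_0<t_1$, and assume that $\bar B_{r_0}\subset G_{t_0}$. Let $C^j_t$ be the flow starting from $G_{t_0}\cap\bar B_j$ at time $t_0$. By comparison, $C^j_t\subset C^{j+1}_t\subset G_t$.

Fix $1<\lambda<2$, and let $D_t^j$ be the flow starting from $\lambda C^j_{t_0}$. If $x\in G_{t_0}$ and $r_0\le|x|=r\le j$, then $D^j_{t_0}$ contains
\[x+(\lambda-1)\operatorname{conv}(\bar B_{r_0}\cup\{\pm x\}).\]
This body shrinks to its center $x$, and by \eqref{life} its lifespan tends to infinity with $r$. So for large $r$, the set $G_t\cap\partial B_r$ lies in the interior of $D^j_t$ throughout $[t_0,t_1]$. The maximum principle in $B_r$ now gives
\[G_t\cap B_r\subset D_t^j=\lambda C^j_{t_0+\lambda^{-1-\alpha}(t-t_0)} .\]
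Let $j\to\infty$, then $r\to\infty$, and then $\lambda\to1$. It follows that $h_{C^j_t}$ increases to $h_{G_t}$ for $t_0\le t<t_1$.

By Fact \ref{fact: flow}(2), $h_{C_t^j}(u)$ is a concave function of $(t-t_0)^{1/(1+\alpha)}$. The same is then true of $h_{G_t}(u)$, which is therefore finite either for all $t\in(t_0,t_1)$ or for none. Thus the Gauss image is a fixed open arc $I$, of length at most $\pi$. Letting $t_0\to-\infty$ shows that the speed $h=\mathcal K^\alpha$ is nondecreasing in $t$ on $I$. By \eqref{speed}, $h''+h\ge0$.

Both ends of the curve have infinite length $\int h^{-1/\alpha}d\theta$, so $\liminf h=0$ at both ends of $I$. If $|I|<\pi$, comparison with solutions of $g''+g=0$ gives $h\le0$, which is false. So after a rotation $I=(-\pi/2,\pi/2)$. The function $h/\cos\theta$ is convex in $\tan\theta\in\R$ and has asymptotic slope zero at both ends. Hence it is constant. Then $h''+h=0$, and \eqref{speed} shows that $h=c\cos\theta$ with $c$ independent of time. This is the translator, up to the symmetries of the flow. \qed

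\section{Applications}\label{sec: app}
Through the Legendre transform, Theorem \ref{thm: trans} extends J\"orgens' theorem to a family of decaying right sides.

\begin{corollary}
Let $0<b\le2$. The map $v\mapsto(v(0),Dv(0),D^2v(0))$ is a bijection from the convex solutions of
\[\det D^2v=(1+|y|^2)^{-b/2}\quad\text{on }\R^2\]
onto the triples in which the matrix is positive definite with determinant one.
\end{corollary}
\begin{proof}
Subtract an affine function, and apply Lemma \ref{lem: legendre} and Theorem \ref{thm: trans} with $\alpha=1/(4-b)$.
\end{proof}

\begin{corollary}
For $1/4<\alpha\le1/2$, every translator in $\R^3$ has two perpendicular vertical planes of symmetry, and it is a graph over the plane or over a strip. It is rotationally symmetric if and only if its tip is umbilic.
\end{corollary}
\begin{proof}
By uniqueness, $w$ is invariant under every orthogonal map that preserves $D^2w(0)$. The domain $\Omega$ has area $\int_{\R^2}\mu(|y|)\,dy=\infty$. An unbounded, centrally symmetric convex domain is a strip or the plane.
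\end{proof}

For $\alpha>1/2$, the oval of Theorem \ref{thm: curves} is the solution of Theorem A, so it lies in a strip. For smaller powers it behaves differently.

\begin{corollary}
For $1/3<\alpha\le1/2$, the oval sweeps out the whole plane.
\end{corollary}
\begin{proof}
Otherwise, by central symmetry, all $L_s$ lie in one strip $\{|x_2|\le W\}$. By \eqref{curvim1}, the bodies $K_s$ then decrease to a subset of the $x_1$-axis, and
\[\int_{-\pi/2}^{\pi/2}h^{-1/\alpha}\cos\theta\,d\theta\le2W .\]
By monotone convergence $(\cos\theta)^{1-1/\alpha}$ is integrable on $(-\pi/2,\pi/2)$. This forces $\alpha>1/2$.
\end{proof}

\end{document}
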